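\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\DeclareMathOperator\mat{M}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Cent{C}
\DeclareMathOperator\Frac{Frac}

\title{The Diophantine problem \\ in finitely generated noncommutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hilbert's tenth problem is undecidable over every infinite finitely generated commutative ring. We show that this fails for associative rings in general. For every prime \( p \) there is an infinite two-generated unital ring \( R \) of characteristic \( p \) in which solvability of systems of equations is decidable. It is also decidable in all finitely generated subrings of \( \mat_n(R) \) and subgroups of \( \GL_n(R) \). On the other hand, the problem is undecidable in every finitely generated ring with an infinite PI quotient. Together these results determine the varieties of rings to which the commutative theorem extends.
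\end{abstract}

\section{Introduction}

Let \( R \) be a ring with generators \( \vec a = (a_1, \ldots, a_g) \). All our rings are associative and unital, and subrings and homomorphisms respect the identity. A \textit{system of equations} over \( R \) is a finite list
\[
	f_1(\vec a, \vec z) = \ldots = f_s(\vec a, \vec z) = 0,
\]
where \( f_i \) are noncommutative polynomials with integer coefficients and the unknowns \( \vec z = (z_1, \ldots, z_m) \) range over \( R \). The \textit{Diophantine problem} \( \mathcal D(R) \), or Hilbert's tenth problem over \( R \), is \textit{decidable} if some algorithm takes the polynomials \( f_i \) and tells whether the system has a solution. This does not depend on the choice of generators. For a finitely generated algebra over a computable field \( K \) we allow coefficients from \( K \), and for a finitely generated group we use group words instead of polynomials.

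Finite rings clearly have decidable Diophantine problem. Among finitely generated commutative rings there are no other examples. The case of \( \mathbb Z \) is Matiyasevich's theorem \cite{matiyasevich} and the case of \( \mathbb F_p[t] \) is due to Jan Denef \cite{denef}. Alexandra Shlapentokh treated rings of integers of global function fields, see \cite{shlapentokh}, and Kirsten Eisentr\"ager \cite{eis-thesis} reduced the general statement to rings of integers of number fields. Peter Koymans and Carlo Pagano \cite{koy-pag} completed the proof, and Alp\"oge, Bhargava, Ho, and Shnidman \cite{abhs} gave another one.

The known results on noncommutative rings point in the same direction. Vitaly Roman'kov \cite{romankov} proved undecidability for free rings. Olga Kharlampovich and Alexei Myasnikov \cite{kha-mya} proved it for free associative algebras and many group algebras over an arbitrary field. Garreta, Myasnikov, and Ovchinnikov \cite{gmo} interpreted rings of integers of global fields by equations in several further classes of finitely generated rings, including the infinite rings that are finite modules over a finitely generated central subring. These works leave open whether Hilbert's tenth problem is undecidable over \textit{every} infinite finitely generated ring. To our knowledge, no counterexample was known.

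We answer this question in the negative. For every prime \( p \) we construct an infinite ring \( R = \mathbb F_p \langle x, y \rangle / J \) with decidable \( \mathcal D(R) \), see theorem \ref{ring}. The algorithm comes from a local-global principle (theorem \ref{loc-glob}): a system written with \( \ell \) bits has a solution in \( R \) if and only if it has one in the finite ring \( R / (x, y)^{20 \ell} \). The same construction gives infinite-dimensional two-generated algebras with decidable Diophantine problem over the field of algebraic numbers (theorem \ref{algebra}). In the opposite direction, we extend the commutative theorem to all finitely generated rings with an infinite quotient satisfying a polynomial identity (theorem \ref{pi}). It follows that the commutative theorem extends to a variety of rings precisely when, for every prime \( p \), the variety misses some \( \mathbb F_p \)-algebra (theorem \ref{variety}).

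The construction follows the plan of Golod's nil algebras \cite{golod}. One lists countably many requirements and meets each of them by relations of such high degree that the Golod--Shafarevich inequality \cite{gol-sha} keeps the algebra infinite. Turning a good approximation into a new relation is also a known device. Ershov and Jaikin-Zapirain \cite{ers-jai-pwd} use it to control finitely generated subgroups in quotients of Golod--Shafarevich groups, see also the survey \cite{ershov}. We apply it to approximate solutions of all systems of equations, with the precision fixed in advance. The solvability of each system is then settled at a known finite step, so the construction itself is the decision procedure. For theorem \ref{pi} we extract a commutative ring from a centralizer, as is done in \cite{kha-mya}, and then use the Koymans--Pagano theorem.

There are consequences for groups as well (theorem \ref{group}). For example, the elementary group \( \mathrm E_3(R) \) is an infinite residually finite periodic group with property (T) and decidable Diophantine problem. In contrast, \( \mathcal D(\mathrm{SL}_3(A)) \) is undecidable for every infinite finitely generated commutative ring \( A \) by \cite{bmp} and \cite{koy-pag}.

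Our rings have positive characteristic and are defined by infinitely many relations. We do not know whether an infinite finitely presented ring, or a finitely generated ring of characteristic zero, can have decidable Diophantine problem. By theorem \ref{pi}, such a ring cannot have a non-zero finite-dimensional complex representation.

\section{Systems over free algebras}

Let \( K \) be a \textit{computable field}, i.e. a field whose elements are numbered by \( \mathbb N \) or by a finite set so that the operations are computable. Let \( F = K \langle x, y \rangle \) be the free associative algebra, graded by the length of words, and let \( I \) be its ideal generated by \( x \) and \( y \). Thus \( I^N \) is spanned by the words of length at least \( N \). We write \( (H) \) for the two-sided ideal generated by \( H \subseteq F \).

We use the Golod--Shafarevich theorem in the following form, see \cite{gol-sha} or \cite[corollary 2.2]{ershov}.
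\begin{itemize}
	\item[(GS)]
	Let \( H \subseteq F \) be a set of homogeneous elements of positive degree. If
	\[
		1 - 2 \tau + \sum_{h \in H} \tau^{\deg h} < 0
	\]
	for some \( 0 < \tau < 1 \), then \( F / (H) \) is infinite-dimensional.
\end{itemize}

It is convenient to write all equations over \( F \) and to allow restrictions on the unknowns. A \textit{system} consists of polynomials
\[
	f_1, \ldots, f_s \in K \langle x, y, z_1, \ldots, z_m \rangle
\]
and a subset \( C \subseteq F^m \), called its \textit{range}. A \textit{solution modulo} an ideal \( J \) of \( F \) is a tuple \( \vec c \in C \) such that \( f_i(x, y, \vec c) \in J \) for all \( i \). Such a tuple exists if and only if the equations \( f_i = 0 \) have a solution in \( F / J \) lying in the image of \( C \). We consider two classes of systems.
\begin{itemize}
	\item
	\textit{Ordinary systems} have the range \( F^m \).

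	\item
	\textit{Constrained systems} are defined only for \( K = \mathbb F_p \). Here the unknowns are the entries of several square matrices \( Z_1, \ldots, Z_k \), and the range is \( C_1 \times \ldots \times C_k \). Each \( C_j \subseteq \mat_{n_j}(F) \) is either a subring or a multiplicative submonoid, given by a finite list of generators. Matrix equations are written entry by entry.
\end{itemize}
Over \( \mathbb F_p \) every ordinary system is a constrained one, because the ring \( F = \mat_1(F) \) is generated by \( x \) and \( y \).

For each class fix an effective encoding of its systems by non-empty binary words. We require that the set of codes is decidable and that every equation takes at least one bit. The \textit{length} of a system is the length of its code. So there are at most \( 2^\ell \) systems of length \( \ell \), and each of them has at most \( \ell \) equations.

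\section{Technical lemmas}

The first lemma is used in the decidability results.

\begin{lemma}
	\label{truncated}
	Consider either class of systems. There is an algorithm with an oracle for \( \mathcal D(K) \) that takes a system, a finite set \( H \subseteq F \), and an integer \( N \geq 1 \), decides whether the system has a solution modulo \( (H) + I^N \), and finds a solution if there is one. For \( K = \mathbb F_p \) no oracle is needed.
\end{lemma}
\begin{proof}
	The algebra \( Q = F / ((H) + I^N) \) is the quotient of the finite-dimensional space \( F / I^N \) by the span of the elements \( u h v \), where \( h \in H \) and \( u \), \( v \) are words of length less than \( N \). By linear algebra we find words forming a basis of \( Q \) and the multiplication table in this basis.

	For an ordinary system, expand every unknown in this basis. The equations become a finite system of commutative polynomial equations over \( K \) in the coordinates. The oracle tells whether it is solvable, and in that case we find a solution by exhaustive search.

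	Now let \( K = \mathbb F_p \) and take a constrained system. The rings \( \mat_{n_j}(Q) \) are finite. To list the image of \( C_j \) in \( \mat_{n_j}(Q) \), start with the identity matrix and the generators and apply the ring operations, or only multiplication in the monoid case, until no new image appears. This also provides a preimage in \( C_j \) of every listed element. It remains to try finitely many tuples.
\end{proof}

The remaining lemmas are needed only for theorems \ref{pi} and \ref{variety}. The next one is standard.

\begin{lemma}
	\label{prime}
	Every infinite finitely generated ring has an infinite prime quotient.
\end{lemma}
\begin{proof}
	Finite rings are finitely presented, so an ideal of finite index in a finitely generated ring is finitely generated as an ideal. Hence the union of a chain of ideals of infinite index has infinite index. By Zorn's lemma there is an infinite quotient \( B \) in which all non-zero ideals have finite index.

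	Suppose that \( \mathfrak a \mathfrak b = 0 \) for non-zero ideals \( \mathfrak a \) and \( \mathfrak b \) of \( B \). Then \( \mathfrak c = \mathfrak a \cap \mathfrak b \) has finite index and \( \mathfrak c^2 = 0 \). So \( \mathfrak c \) is a finitely generated bimodule over the finite ring \( B / \mathfrak c \). It follows that \( \mathfrak c \) and \( B \) are finite, a contradiction.
\end{proof}

A ring is called a \textit{PI-ring} if it satisfies an identity \( f = 0 \), where \( f \) is a noncommutative polynomial whose integer coefficients have greatest common divisor \( 1 \). This class is closed under quotients and contains all rings of matrices over commutative rings. If \( B \) is a prime PI-ring, then \( f \) remains non-zero as a polynomial over its center \( Z \). So the theorem of Posner and Rowen \cite{posner, rowen} applies: \( Z \) is a domain and \( B \) embeds in \( B \otimes_Z \Frac(Z) \), which is a finite-dimensional central simple algebra over \( \Frac(Z) \). We denote the centralizer of \( a \in B \) by \( \Cent_B(a) \).

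\begin{lemma}
	\label{character}
	Let \( B \) be an infinite finitely generated prime PI-ring. Then there are an element \( a \in B \), a finitely generated commutative domain \( D \), and a ring homomorphism \( \chi \colon \Cent_B(a) \to D \) such that either \( D \) has characteristic zero or \( \chi(a) \) is transcendental over the prime field.
\end{lemma}
\begin{proof}
	The center \( Z \) of \( B \) is infinite. Indeed, otherwise it is a finite field and \( B \) is finite by the Posner--Rowen theorem. Let \( \Omega \) be an algebraic closure of \( \Frac(Z) \). By the same theorem we may assume that \( B \subseteq \mat_n(\Omega) \), that \( B \) spans \( \mat_n(\Omega) \) over \( \Omega \), and that \( Z \) consists of scalar matrices.

	Choose an \( \Omega \)-basis \( b_1, \ldots, b_{n^2} \) of \( \mat_n(\Omega) \) inside \( B \). The product of the determinant of \( \sum u_i b_i \) and the discriminant of its characteristic polynomial is a non-zero polynomial in the variables \( u_i \). Since \( Z \) is infinite, it takes a non-zero value on \( Z^{n^2} \). Thus some \( b \in B \) has a simple non-zero eigenvalue. After a change of basis the corresponding eigenspace is the first coordinate line.

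	Let \( D \subseteq \Omega \) be the ring generated by the entries of finitely many generators of \( B \). Then \( B \subseteq \mat_n(D) \) and \( Z \subseteq D \). Every matrix commuting with \( b \) preserves the first coordinate line, so \( \chi(c) = c_{11} \) is a ring homomorphism \( \Cent_B(b) \to D \), and \( \chi(b) \neq 0 \).

	If \( D \) has characteristic zero or \( \chi(b) \) is transcendental, take \( a = b \). Otherwise \( D \) has characteristic \( p > 0 \) and \( \chi(b) \) is algebraic over \( \mathbb F_p \). The finitely generated field \( \Frac(D) \) has only finitely many elements algebraic over \( \mathbb F_p \), so \( Z \) contains a transcendental element \( z \). Then \( a = z b \) has the same centralizer as \( b \), and \( \chi(a) = z \chi(b) \) is transcendental.
\end{proof}

The next lemma relies on two known results.
\begin{itemize}
	\item[(KP)]
	The Diophantine problem is undecidable in every infinite finitely generated commutative ring \cite[theorem 1.1]{koy-pag}.

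	\item[(Int)]
	Let \( L \) be a global field and \( V \subseteq L \) the valuation ring of a non-archimedean place. Then \( V \) is Diophantine in \( L \). In other words, there is a finite system of polynomial equations \( T(u, \vec v) \) over \( L \) such that \( u \in L \) lies in \( V \) if and only if \( T(u, \vec v) \) has a solution \( \vec v \) in \( L \). This goes back to Rumely \cite{rumely}, see \cite{eis-int} or \cite[chapter 4]{shlapentokh}.
\end{itemize}
To express that a denominator is non-zero we use the device of Denef and Lipshitz \cite{den-lip}.

\begin{lemma}
	\label{inseparable}
	Let \( A \) be \( \mathbb Z \) or \( \mathbb F_p[t] \) and let \( D \supseteq A \) be a finitely generated commutative domain. No algorithm accepts all systems of commutative polynomial equations over \( A \) that have a solution in \( A \) and rejects all those that have no solution in \( D \).
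\end{lemma}
\begin{proof}
	Let \( L \) be the quotient of \( D \otimes_A \Frac(A) \) by a maximal ideal. By the Nullstellensatz \( L \) is a finite extension of \( \Frac(A) \), so it is a global field. The integral closure \( O \) of \( A \) in \( L \) is a Dedekind domain and a free \( A \)-module of finite rank. Every element of \( L \) is a fraction with numerator in \( O \) and denominator in \( A \). Hence the image of \( D \) lies in \( \Lambda = O[1 / q] \) for some non-zero \( q \in A \). A system without solutions in \( \Lambda \) has none in \( D \), so we may replace \( D \) by \( \Lambda \). Note that
	\[
		O = \Lambda \cap \bigcap_{\mathfrak p \ni q} O_{\mathfrak p},
	\]
	where \( \mathfrak p \) runs over the finitely many maximal ideals of \( O \) containing \( q \). Fix two non-associated primes \( \pi_1, \pi_2 \in A \) not dividing \( q \). They are not invertible in \( \Lambda \), since \( \Lambda \) is a non-zero free module over \( A[1 / q] \).

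	Let \( S(\vec u) \) be a system over \( O \). By (Int) we can write down a system \( T(\vec u, \vec v) \) with coefficients in \( O \) that has a solution \( \vec v \) in \( L \) if and only if \( u_i \in O_{\mathfrak p} \) for all \( i \) and all \( \mathfrak p \ni q \). Substitute \( \vec v = \vec w / d \) and multiply by a power of \( d \) to get a polynomial system \( T^*(\vec u, \vec w, d) \). Let \( S' \) be the system
	\[
		S(\vec u),
		\qquad
		T^*(\vec u, \vec w, d),
		\qquad
		d e = (\pi_1 h - 1) (\pi_2 h - 1)
	\]
	in the unknowns \( \vec u \), \( \vec w \), \( d \), \( e \), \( h \).

	Suppose that \( S \) has a solution \( \vec u \) in \( O \). Choose a solution \( \vec v \) of \( T(\vec u, \vec v) \) and its common denominator \( d \in A \setminus \{ 0 \} \). Write \( d = d_1 d_2 \), where \( d_1 \) is prime to \( \pi_1 \) and \( d_2 \) is a power of \( \pi_1 \). By the Chinese remainder theorem there is \( h \in A \) with \( \pi_1 h \equiv 1 \pmod{d_1} \) and \( \pi_2 h \equiv 1 \pmod{d_2} \). So \( S' \) has a solution in \( O \).

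	Conversely, take a solution of \( S' \) in \( \Lambda \). The right-hand side of the last equation is non-zero, so \( d \neq 0 \) and \( T(\vec u, \vec w / d) \) holds. Hence all \( u_i \) lie in \( O \), and \( S \) has a solution in \( O \).

	Finally, we restrict scalars to \( A \). Let \( \omega_1, \ldots, \omega_r \) be a basis of \( O \) over \( A \). Replace every unknown \( z \) of \( S' \) by \( \sum_j \omega_j z_j \) with new unknowns \( z_j \). Each polynomial \( f \) of \( S' \) becomes \( \sum_j \omega_j f_j \) for unique polynomials \( f_j \) with coefficients in \( A \). Let \( S'' \) consist of all the equations \( f_j = 0 \). The coordinates of a solution of \( S' \) in \( O \) form a solution of \( S'' \) in \( A \). A solution of \( S'' \) in \( \Lambda \) gives a solution \( z = \sum_j \omega_j z_j \) of \( S' \) in \( \Lambda \).

	Thus \( S'' \) has a solution in \( A \) if \( S \) has one in \( O \), and otherwise \( S'' \) has no solution in \( \Lambda \). Since \( S'' \) is computable from \( S \), an algorithm as in the statement would decide \( \mathcal D(O) \). This contradicts (KP).
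\end{proof}

\section{A local-global principle}

\begin{theorem}
	\label{loc-glob}
	Let \( \mathcal S \) be the class of ordinary systems over a computable field \( K \) or the class of constrained systems over \( K = \mathbb F_p \). Then there is a homogeneous ideal \( J \subseteq I \) of \( F \) with the following properties.
	\begin{enumerate}
		\item
		The algebra \( F / J \) is infinite-dimensional.

		\item
		A system from \( \mathcal S \) of length \( \ell \) has a solution modulo \( J \) if and only if it has a solution modulo \( J + I^{20 \ell} \).

		\item
		There is an algorithm with an oracle for \( \mathcal D(K) \) deciding whether a system from \( \mathcal S \) has a solution modulo \( J \). For \( K = \mathbb F_p \) no oracle is needed.
	\end{enumerate}
\end{theorem}
\begin{proof}
	We construct finite sets \( H_1, H_2, \ldots \) of homogeneous elements by induction. Put \( J_0 = 0 \) and \( J_\ell = (H_1 \cup \ldots \cup H_\ell) \).

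	At the step \( \ell \geq 1 \) apply lemma \ref{truncated} to every system \( S \in \mathcal S \) of length \( \ell \) and the ideal \( J_{\ell - 1} + I^{20 \ell} \). Call \( S \) \textit{accepted} if it has a solution modulo this ideal, and in that case let \( \vec c_S \) be the solution found by the algorithm. Let \( H_\ell \) consist of the non-zero homogeneous components of degree at least \( 20 \ell \) of all the elements
	\[
		f(x, y, \vec c_S) \in F,
	\]
	where \( S \) is an accepted system of length \( \ell \) and \( f \) is one of its polynomials. Finally, put \( J = \bigcup_\ell J_\ell \).

	The systems of length \( \ell \) have at most \( \ell\, 2^\ell \leq 4^\ell \) equations in total. So \( H_\ell \) has at most \( 4^\ell \) elements in each degree \( n \geq 20 \ell \) and none in smaller degrees. Take \( \tau = 3 / 4 \). Since \( 16 \cdot 3^{10} < 4^{10} \), we have \( \tau^{20} < 1 / 256 \) and
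	\[
		\sum_{\ell \geq 1} \sum_{h \in H_\ell} \tau^{\deg h}
		\leq
		\sum_{\ell \geq 1} 4^\ell\, \frac{\tau^{20 \ell}}{1 - \tau}
		\leq
		4 \sum_{\ell \geq 1} 64^{-\ell}
		=
		\frac 4 {63}
		<
		\frac 1 2
		=
		2 \tau - 1.
	\]
	The first claim now follows from (GS).

	For \( k \geq \ell \) we have \( H_k \subseteq I^{20 k} \subseteq I^{20 \ell} \). Therefore
	\[
		J + I^{20 \ell} = J_{\ell - 1} + I^{20 \ell},
	\]
	and a system \( S \) of length \( \ell \) is accepted if and only if it has a solution modulo \( J + I^{20 \ell} \). In particular, every system with a solution modulo \( J \) is accepted.

	Conversely, let \( S \) be accepted and let \( f \) be one of its polynomials. The element \( f(x, y, \vec c_S) \) lies in \( J_{\ell - 1} + I^{20 \ell} \). Its components of degree less than \( 20 \ell \) lie in \( J_{\ell - 1} \), because this ideal is homogeneous. Its other non-zero components belong to \( H_\ell \). Hence \( f(x, y, \vec c_S) \in J_\ell \), and \( \vec c_S \) is a solution modulo \( J \). This proves the second claim.

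	We have shown that a system has a solution modulo \( J \) precisely when it is accepted. For a system of length \( \ell \) this is determined by running the first \( \ell \) steps of the construction, which proves the third claim.
\end{proof}

\section{Main results}

Fix a prime \( p \). Let \( J \) be the ideal from theorem \ref{loc-glob} for the class of constrained systems, and put
\[
	R = \mathbb F_p \langle x, y \rangle / J,
	\qquad
	\mathfrak m = I / J.
\]
The rings \( R / \mathfrak m^N \) are finite, and \( \bigcap_N \mathfrak m^N = 0 \) because \( R \) is graded.

\begin{theorem}
	\label{ring}
	The two-generated ring \( R \) is infinite and its Diophantine problem is decidable. Moreover, the ideal \( \mathfrak m \) is nil, and the Diophantine problem is decidable in every finitely generated subring of \( \mat_n(R) \) for all \( n \geq 1 \).
\end{theorem}
\begin{proof}
	The first statement is theorem \ref{loc-glob}, since ordinary systems are constrained ones.

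	Let \( B \subseteq \mat_n(R) \) be a subring with finitely many generators. Lift them to \( \mat_n(F) \) and let \( C \) be the subring generated by the lifts. It maps onto \( B \). A system of equations over \( B \) therefore translates into a constrained system in which every unknown matrix ranges over \( C \). The former has a solution in \( B \) if and only if the latter has a solution modulo \( J \), and this is decidable by theorem \ref{loc-glob}.

	Finally, take \( a \in I \) and consider the equation \( z = 0 \) with the range \( \{ 1, a, a^2, \ldots \} \). It has a solution modulo every power of \( I \), so it has one modulo \( J \). Thus the image of \( a \) in \( R \) is nilpotent.
\end{proof}

Recall that \( \mathrm E_n(R) \) is the subgroup of \( \GL_n(R) \) generated by the elementary transvections. By a theorem of Ershov and Jaikin-Zapirain \cite{ers-jai-t}, for \( n \geq 3 \) the group \( \mathrm E_n \) over any finitely generated ring has Kazhdan's property (T). In particular, it is finitely generated.

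\begin{theorem}
	\label{group}
	Every finitely generated subgroup \( G \leq \GL_n(R) \) is residually finite and periodic, and \( \mathcal D(G) \) is decidable. This applies to the infinite \( p \)-group \( \langle 1 + x, 1 + y \rangle \leq \GL_1(R) \) and to the infinite Kazhdan groups \( \mathrm E_n(R) \) for \( n \geq 3 \).
\end{theorem}
\begin{proof}
	The homomorphisms to the finite groups \( \GL_n(R / \mathfrak m^N) \) separate the elements of \( G \).

	Take \( g \in G \) and its lift \( \widetilde g \in \mat_n(F) \). Consider the equation \( \widetilde g Z = 1 \), where \( Z \) ranges over the non-negative powers of \( \widetilde g \). It has a solution modulo \( J + I^N \) for every \( N \), since the image of \( g \) in \( \GL_n(R / \mathfrak m^N) \) has finite order. By theorem \ref{loc-glob} it has a solution modulo \( J \), so \( g \) has finite order.

	Let \( C \subseteq \mat_n(F) \) be the submonoid generated by lifts of the generators of \( G \) and of their inverses. It maps onto \( G \). In a system of equations over \( G \), replace the inverse of each unknown \( Z \) by a new unknown \( Z' \) and add the equation \( Z Z' = 1 \). Letting all unknowns range over \( C \), we get a constrained system. It has a solution modulo \( J \) if and only if the original system has a solution in \( G \). So \( \mathcal D(G) \) is decidable by theorem \ref{loc-glob}.

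	For \( a \in \mathfrak m \) and large \( k \) we have \( (1 + a)^{p^k} = 1 + a^{p^k} = 1 \), so \( 1 + \mathfrak m \) is a \( p \)-group. As in \cite{golod}, its subgroup \( \langle 1 + x, 1 + y \rangle \) is infinite because it spans \( R \) over \( \mathbb F_p \). The group \( \mathrm E_n(R) \) is infinite because it contains a copy of the additive group of \( R \).
\end{proof}

\begin{theorem}
	\label{algebra}
	For every computable field \( K \) there is an infinite-dimensional two-generated \( K \)-algebra \( R_K \) such that \( \mathcal D(R_K) \) and \( \mathcal D(K) \) are Turing equivalent. In particular, \( \mathcal D(R_K) \) is decidable if \( K \) is the field of algebraic numbers or the field of real algebraic numbers.
\end{theorem}
\begin{proof}
	Let \( R_K \) be the quotient of \( K \langle x, y \rangle \) by the ideal from theorem \ref{loc-glob} for the class of ordinary systems. By that theorem \( R_K \) is infinite-dimensional and \( \mathcal D(R_K) \) reduces to \( \mathcal D(K) \).

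	Conversely, take a system of commutative equations over \( K \) and order the factors of its monomials arbitrarily. The substitution \( x, y \mapsto 0 \) is a retraction of \( R_K \) onto \( K \). So the resulting system has a solution in \( R_K \) if and only if the original one has a solution in \( K \).

	The last claim holds because algebraically closed and real closed fields admit effective quantifier elimination.
\end{proof}

The next theorem shows that no example as in theorem \ref{ring} satisfies a polynomial identity. Its proof does not require the kernel of the quotient map to be definable by equations.

\begin{theorem}
	\label{pi}
	Let \( P \) be a finitely generated ring with an infinite PI quotient. Then \( \mathcal D(P) \) is undecidable. In particular, this holds if \( P \) is an infinite PI-ring, or if it has a matrix representation with infinite image over a commutative ring.
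\end{theorem}
\begin{proof}
	By lemma \ref{prime} the ring \( P \) maps onto an infinite prime PI-ring \( B \). Take \( a \in B \) and \( \chi \colon \Cent_B(a) \to D \) from lemma \ref{character}, and lift \( a \) to \( \widetilde a \in P \). We get a ring homomorphism
	\[
		\psi \colon \Cent_P(\widetilde a) \to \Cent_B(a) \to D.
	\]
	Let \( \kappa \) be the characteristic of \( D \). Put \( A = \mathbb Z \) if \( \kappa = 0 \), and \( A = \mathbb F_\kappa[t] \) otherwise. In the second case embed \( A \) in \( D \) by \( t \mapsto \chi(a) \).

	Take a system \( f_1(\vec z) = \ldots = f_s(\vec z) = 0 \) of commutative equations over \( A \). Lift its coefficients to \( \mathbb Z[t] \), leaving them unchanged if \( \kappa = 0 \). Substitute \( \widetilde a \) for \( t \) and order the factors of every monomial arbitrarily. Denote the resulting polynomials by \( \widetilde f_i \) and consider the following system over \( P \) in the unknowns \( z_j \) and \( w_i \):
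	\[
		\widetilde f_i(\vec z) = \kappa w_i,
		\qquad
		\widetilde a z_j = z_j \widetilde a,
		\qquad
		\widetilde a w_i = w_i \widetilde a.
	\]

	Suppose that the original system has a solution in \( A \), and lift this solution to \( \mathbb Z[t] \) in the same way. The lifted polynomials take values in \( \kappa \mathbb Z[t] \) on it. The substitution \( t \mapsto \widetilde a \) then gives a solution of the new system in the commutative subring of \( P \) generated by \( \widetilde a \).

	Conversely, every solution of the new system lies in \( \Cent_P(\widetilde a) \), and \( \psi \) maps it to a solution of the original system in \( D \). So an algorithm for \( \mathcal D(P) \) would contradict lemma \ref{inseparable}.
\end{proof}

\begin{theorem}
	\label{variety}
	Let \( \mathcal V \) be a variety of associative unital rings. Then \( \mathcal V \) contains an infinite finitely generated ring with decidable Diophantine problem if and only if it contains all \( \mathbb F_p \)-algebras for some prime \( p \).
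\end{theorem}
\begin{proof}
	If \( \mathcal V \) contains all \( \mathbb F_p \)-algebras, then it contains the ring from theorem \ref{ring}.

	Otherwise for every prime \( p \) the variety has an identity \( f_p = 0 \) with a coefficient not divisible by \( p \). The coefficients of all \( f_p \) generate the unit ideal of \( \mathbb Z \), so the same holds for finitely many of them, say \( f_{p_1}, \ldots, f_{p_k} \). Take new variables \( u_1, \ldots, u_k \). Then \( \sum_i u_i f_{p_i} = 0 \) is an identity of \( \mathcal V \) whose coefficients have greatest common divisor \( 1 \). Thus \( \mathcal V \) consists of PI-rings, and theorem \ref{pi} applies to all its infinite finitely generated members.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abhs}
L.~Alp\"oge, M.~Bhargava, W.~Ho, and A.~Shnidman.
Rank stability in quadratic extensions and Hilbert's tenth problem for the ring of integers of a number field.
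arXiv:2501.18774.

\bibitem{bmp}
E.~Bunina, A.~Myasnikov, and E.~Plotkin.
The Diophantine problem in Chevalley groups.
arXiv:2304.06259.

\bibitem{denef}
J.~Denef.
The Diophantine problem for polynomial rings of positive characteristic.
In \textit{Logic Colloquium '78}, pages 131--145. North-Holland, 1979.

\bibitem{den-lip}
J.~Denef and L.~Lipshitz.
Diophantine sets over some rings of algebraic integers.
\textit{J. London Math. Soc. (2)}, 18:385--391, 1978.

\bibitem{eis-thesis}
K.~Eisentr\"ager.
\textit{Hilbert's tenth problem and arithmetic geometry}.
PhD thesis, University of California, Berkeley, 2003.

\bibitem{eis-int}
K.~Eisentr\"ager.
Integrality at a prime for global fields and the perfect closure of global fields of characteristic \( p > 2 \).
\textit{J. Number Theory}, 114:170--181, 2005.

\bibitem{ershov}
M.~Ershov.
Golod--Shafarevich groups: a survey.
\textit{Internat. J. Algebra Comput.}, 22, 2012. arXiv:1206.0490.

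\bibitem{ers-jai-t}
M.~Ershov and A.~Jaikin-Zapirain.
Property (T) for noncommutative universal lattices.
\textit{Invent. Math.}, 179:303--347, 2010.

\bibitem{ers-jai-pwd}
M.~Ershov and A.~Jaikin-Zapirain.
Groups of positive weighted deficiency and their applications.
\textit{J. Reine Angew. Math.}, 677:71--134, 2013.

\bibitem{gmo}
A.~Garreta, A.~Myasnikov, and D.~Ovchinnikov.
Studying the Diophantine problem in finitely generated rings and algebras via bilinear maps.
arXiv:1805.02573.

\bibitem{golod}
E.~S. Golod.
On nil-algebras and finitely approximable \( p \)-groups.
\textit{Izv. Akad. Nauk SSSR Ser. Mat.}, 28:273--276, 1964.

\bibitem{gol-sha}
E.~S. Golod and I.~R. Shafarevich.
On the class field tower.
\textit{Izv. Akad. Nauk SSSR Ser. Mat.}, 28:261--272, 1964.

\bibitem{kha-mya}
O.~Kharlampovich and A.~Myasnikov.
Equations in algebras.
\textit{Internat. J. Algebra Comput.}, 28, 2018. arXiv:1606.03617.

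\bibitem{koy-pag}
P.~Koymans and C.~Pagano.
Hilbert's tenth problem via additive combinatorics.
arXiv:2412.01768.

\bibitem{matiyasevich}
Yu.~V. Matiyasevich.
Enumerable sets are Diophantine.
\textit{Dokl. Akad. Nauk SSSR}, 191:279--282, 1970.

\bibitem{posner}
E.~C. Posner.
Prime rings satisfying a polynomial identity.
\textit{Proc. Amer. Math. Soc.}, 11:180--183, 1960.

\bibitem{romankov}
V.~A. Roman'kov.
Unsolvability of the endomorphic reducibility problem in free nilpotent groups and in free rings.
\textit{Algebra i Logika}, 16:457--471, 1977.

\bibitem{rowen}
L.~H. Rowen.
Some results on the center of a ring with polynomial identity.
\textit{Bull. Amer. Math. Soc.}, 79:219--223, 1973.

\bibitem{rumely}
R.~S. Rumely.
Undecidability and definability for the theory of global fields.
\textit{Trans. Amer. Math. Soc.}, 262:195--217, 1980.

\bibitem{shlapentokh}
A.~Shlapentokh.
\textit{Hilbert's tenth problem: Diophantine classes and extensions to global fields}.
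Cambridge University Press, 2007.

\end{thebibliography}

\end{document}
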